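\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\opt}{\mathit{opt}}
\newcommand{\lp}{\mathit{lp}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\load}{\mathrm{load}}

\begin{document}

\title{Near-linear approximation guarantees for the minimum cost
subset $k$-connected subgraph problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an $n$-vertex graph with edge costs and a set $T$ of terminals, the
subset $k$-connected subgraph problem asks for a cheapest subgraph with $k$
openly disjoint paths between any two terminals. The best known guarantees,
from the work of Laekhanukit and of Nutov, are $O(k^2)$ in general and
$O(k\log k)$ when $|T|$ is sufficiently larger than $k$. We obtain
\[
O(k\log^8 n)\ \mbox{ for every } T,
\qquad\qquad
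O(k)\ \mbox{ if } |T|\ge k+\sqrt{k}\log k .
\]
The first bound holds for the general vertex-connectivity survivable network
design problem, where the previous bound was $O(k^3\log n)$. The second holds
for the rooted problem with any number of terminals. Both are relative to the
standard LP, and we show that this LP has integrality gap $\Omega(k/\log^2k)$
in both settings. We also construct exponentially large instances with $|T|<k$
and gap $k^{3/2-o(1)}$. Thus no guarantee relative to this LP can be both
near-linear in $k$ and independent of $n$.
\end{abstract}

\section{Introduction}

We study the \emph{minimum cost subset $k$-connected subgraph problem}, or
subset $k$-connectivity. The input is an undirected graph $G=(V,E)$ with
nonnegative edge costs and a set $T\subseteq V$ of terminals. We must buy a
cheapest set of edges in which any two terminals are joined by $k$ openly
disjoint paths. In the \emph{rooted} problem the paths are needed only between
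a root $r$ and each terminal. Both are special cases of the
vertex-connectivity survivable network design problem (VC-SNDP), in which each
pair has its own requirement, at most $k$.

After a sequence of papers \cite{CCK08,CK08,ChK09}, Nutov~\cite{Nutov12} gave
an $O(k\log k)$-approximation for the rooted problem.
Laekhanukit~\cite{Lae11} used it to approximate subset $k$-connectivity within
$O(k\log^2k)$ for $|T|\ge2k$ and within $O(k\log k)$ for $|T|\ge k^2$.
Nutov~\cite{Nutov11} then obtained $O((k+\mu^2\log\mu)\log k)$ for $|T|>k$,
where $\mu=3|T|/(|T|-k)$. For $|T|\le k$, the best bound that we know of is
still $O(|T|^2)$, obtained by treating each pair separately. Laekhanukit
suggested that instances with $|T|\approx k$ are the hardest.

We improve the guarantee in both ranges. For $|T|\ge k+\sqrt k\log k$, and for
the rooted problem, we remove the logarithm and obtain $O(k)$. For arbitrary
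$T$ we obtain $O(k\log^8n)$. The latter algorithm makes no use of the
uniformity of the requirements, so it applies to VC-SNDP.

It is natural to hope that the standard LP can be rounded within $O(k)$, or at
least $k\,\mathrm{polylog}\,k$, for every $T$. We disprove this: with $|T|<k$
the integrality gap can be $k^{3/2-o(1)}$. For this LP, therefore, instances
with few terminals are indeed harder than instances with many.

\medskip\noindent{\bf Related Work.}
Chuzhoy and Khanna~\cite{CK12} gave an $O(k^3\log|T|)$-approximation for
VC-SNDP. Subset $k$-connectivity is Label-Cover hard~\cite{KKL04}, and the
rooted problem is hard to approximate within $k^{\Omega(1)}$~\cite{CLNV12}.
Chakraborty, Chuzhoy and Khanna~\cite{CCK08} proved an integrality gap of
$\tilde\Omega(k^{1/3})$ for VC-SNDP. For $T=V$, Belgi and Nutov~\cite{BN26}
recently obtained a constant ratio. Tree embeddings, which we use below, have
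been applied to network design under \emph{edge} failures in
\cite{CGL15,CLLZ22,CJ24}.

\section{Preliminaries and Results}

Graphs are simple, instances are feasible, $k\ge2$, and logarithms are to base
two. For a vertex set $U$ in the graph under discussion, $\Gamma(U)$ is the set
of its neighbors outside $U$, and $U^*=V-(U\cup\Gamma(U))$. We write
$\delta(U,W)$ for the set of edges of $G$ between $U$ and $W$.

The \emph{standard LP} minimizes $c(x)=\sum_ec_ex_e$ over $x\in[0,1]^E$ subject
to
\[
x(\delta(U,W))\ \ge\ k_{st}-|V-(U\cup W)|
\]
for every pair $s,t$ with requirement $k_{st}$ and all disjoint sets $U\ni s$,
$W\ni t$. Equivalently, there is an $s,t$-flow of value $k_{st}$ when edges
have capacities $x$ and vertices other than $s,t$ have capacity one. We denote
the LP optimum by $\lp$ and the integral optimum by $\opt$. The
\emph{integrality gap} of an instance is $\opt/\lp$.

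Our results are the following.

\begin{theorem}\label{thm:many}
A solution of cost $O(k)\cdot\lp$ can be found in polynomial time for the
rooted problem, and for subset $k$-connectivity with $|T|\ge k+\sqrt k\log k$.
\end{theorem}

\begin{theorem}\label{thm:any}
A solution of expected cost $O(k\log^8n)\cdot\lp$ can be found in expected
polynomial time for VC-SNDP, and hence for subset $k$-connectivity with any
number of terminals.
\end{theorem}

\begin{theorem}\label{thm:gap}
Each of the following holds for infinitely many $k$.
\begin{itemize}
\item[(i)] The rooted and the subset problem have instances with $n=O(k)$ and
integrality gap $\Omega(k/\log^2k)$. The subset problem also has this gap on
instances with any prescribed number $|T|\ge k$ of terminals.
\item[(ii)] The subset problem has instances with $|T|<k$ and integrality gap
at least $k^{3/2}/2^{O(\sqrt{\log k})}$.
\end{itemize}
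\end{theorem}

Several ingredients come from earlier work. Theorem~\ref{thm:many} combines
Nutov's augmentation algorithms with a preprocessing step. The cost of that
step was bounded by $O(k)\cdot\opt$ by Chekuri and Korula~\cite{ChK09}, and its
role is like that of the degree cover for $T=V$ (see~\cite{BN26}). In
Theorem~\ref{thm:any}, rounding on R\"acke's trees follows~\cite{CGL15}, and a
union bound over the pieces left by a failure appears in~\cite{CLLZ22}. Our
hierarchy of separators is a weighted form of those used for connectivity
queries under vertex failures~\cite{DP20,LS22,LPS25}. The main new step is
Lemma~\ref{lmm:feasible}, which uses this hierarchy to make tree rounding
survive vertex failures with a loss linear in $k$.

\medskip\noindent{\bf Organization:}
Section~\ref{sec:many} proves Theorem~\ref{thm:many}, and the rest of
Section~\ref{sec:algo} proves Theorem~\ref{thm:any}. Section~\ref{sec:gap}
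proves Theorem~\ref{thm:gap}.

\section{Approximation algorithms}\label{sec:algo}

In this section we assume that no two terminals, counting the root, are
adjacent. Subdividing edges achieves this without changing $\opt$ or $\lp$.

\subsection{An $O(k)$-approximation algorithm for $|T|\ge k+\sqrt k\log k$}
\label{sec:many}

We raise the connectivity of the current graph $H$ one unit at a time. When $j$
units are missing, the known algorithms pay $O(k)\cdot\lp/j$, and summing over
$j$ gives the factor $k\log k$. We first make all deficient sets large. The
payment then drops to $O(k/j)\cdot\lp/j$, and the sum is $O(k)\cdot\lp$.

We begin with the rooted problem, where $r\notin T$. A vertex set $K$ is
\emph{$k$-element-connected} if any two of its vertices are joined by $k$ paths
that share no edge and no vertex outside $K$. We need three known results.

\begin{theorem}\label{thm:known}
\leavevmode
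\begin{itemize}
\item[(a)] {\rm\cite{FJW06}} Let $x\in[0,1]^E$ support a flow of value $k$
between any two vertices of $K$, with unit capacities on the vertices outside
$K$. Then $K$ is $k$-element-connected in some subgraph of cost at most $2c(x)$.
\item[(b)] {\rm\cite{CK08,ChK09}} Let $K$ be $k$-element-connected in a graph
$H$, with $|K|\ge2$. Then each $t\in K$ has $k$ paths to $K-t$, pairwise
disjoint outside $K$ and with no inner vertex in $K$, such that the costs of
all $k|K|$ paths sum to at most $2c(H)$.
\item[(c)] {\rm(\cite{Nutov12}; see~\cite{Lae11} for this form.)} Let $H$ have
$\ell$ openly disjoint paths from $r$ to each terminal. Call $U$ \emph{tight}
if $U\cap T\ne\emptyset$, $r\in U^*$ and $|\Gamma(U)|=\ell$. Suppose that every
tight set has at least $\phi$ terminals, and that $y\ge0$ satisfies
$y(\delta(U,U^*))\ge1$ for all tight $U$. Then the rooted connectivity can be
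raised to $\ell+1$ in polynomial time at cost $O(1+\ell/\phi)\,c(y)$.
\end{itemize}
\end{theorem}

A \emph{fan} of a terminal $t$ is a set of $k$ paths from $t$ to
$(T-t)\cup\{r\}$ such that no vertex other than $t$ and $r$ lies on two of
them. A cheapest fan is found by a minimum cost flow computation. Let $f_t$ be
its cost.

\begin{lemma}\label{lmm:fans}
$\sum_{t\in T}f_t\le(8k+4)\,\lp$.
\end{lemma}

\begin{proof}
Fix a cheapest fan for each $t$, and stop each of its paths at the first
terminal after $t$. The fan then contains at most $k$ other terminals. Draw an
arc from $t$ to each of them. The resulting digraph has out-degree at most $k$,
so it has a proper coloring with $2k+1$ colors.

Let $K$ be a color class. Any cut between two terminals of $K$ that does not
remove $r$ separates one of them from $r$. Hence Theorem~\ref{thm:known}(a)
applies to $K\cup\{r\}$ and an optimal LP solution. By part (b), each $t\in K$
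has a system $\mathcal P_t$ of $k$ paths to $(K-t)\cup\{r\}$, disjoint outside
$K\cup\{r\}$, and these systems cost at most $4\,\lp$ in total.

Take the fan of $t$ with weight $1-1/k$ and $\mathcal P_t$ with weight $1/k$.
The fan avoids $K-t$, so this flow of value $k$ puts at most one unit on each
vertex other than $t$ and $r$. By integrality of minimum cost flows, it costs
at least $f_t$. Thus $c(\mathcal P_t)\ge f_t$, and
$\sum_{t\in K}f_t\le4\,\lp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}, rooted problem]
Buy a cheapest fan of every terminal, and then apply
Theorem~\ref{thm:known}(c) for $\ell=0,\dots,k-1$. Let $U$ be tight in step
$\ell$, and let $t\in U\cap T$. At most $\ell$ paths of the fan of $t$ meet
$\Gamma(U)$, and the others end at distinct terminals in $U$. So we may take
$\phi=k-\ell$. We may also take $y=x/(k-\ell)$, where $x$ is an optimal LP
solution. With $j=k-\ell$, the total cost is at most
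\[
(8k+4)\,\lp+\sum_{j=1}^kO(k/j)\cdot\frac{\lp}{j}=O(k)\cdot\lp.\qedhere
\]
\end{proof}

For the subset problem we use one more result of Nutov.

\begin{theorem}[\cite{Nutov11}]\label{thm:pairs}
Let $T$ be $\ell$-connected in $H$, with $|T|>\ell$. Call $U$ \emph{tight} if
$U$ and $U^*$ both contain terminals and $|\Gamma(U)|=\ell$. Let $\nu$ be the
largest number of tight sets that are pairwise disjoint on $T$, and let
$\mu_\ell=3|T|/(|T|-\ell)$. In polynomial time one can find
$\nu+O(\mu_\ell^2\log\mu_\ell)$ pairs of terminals such that, for every tight
$U$, some pair has one end in $U$ and the other in $U^*$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:many}, subset problem]
We use root padding~\cite{KR96,Lae11} once, with the full requirement $k$. Join
a new root by free edges to a set $R$ of $k$ terminals. An optimal LP solution
$x$, with value one on the new edges, is feasible for the rooted LP. Indeed,
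consider a constraint $(U,W)$ with the root in $W$. If $W$ contains a terminal,
the constraint follows from the subset LP. Otherwise each vertex of $R$ lies
outside $U\cup W$ or contributes its root edge.

Solve the rooted instance at cost $O(k)\cdot\lp$ and delete the root. Each
terminal $t$ now has paths to all $k$ vertices of $R$ that are disjoint apart
from $t$.

For $\ell=0,\dots,k-1$, make each pair given by Theorem~\ref{thm:pairs}
$(\ell+1)$-connected by a minimum cost flow, with the edges of $H$ free. No
tight set survives, so $T$ becomes $(\ell+1)$-connected. Put $j=k-\ell$. One
pair costs at most $\lp/j$, since its LP flow with weight $1/j$ and its $\ell$
paths in $H$ with weight $1-1/j$ form a flow of value $\ell+1$. Every tight set
contains at least $j$ vertices of $R$, so $\nu\le k/j$. The total cost of these
steps is
\[
\sum_{j=1}^k\Bigl(\frac kj+O(\mu_k^2\log\mu_k)\Bigr)\frac{\lp}{j}
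=O(k+\mu_k^2\log\mu_k\log k)\cdot\lp .
\]
If $|T|\ge k+\sqrt k\log k$, then $\mu_k=O(\sqrt k/\log k)$ and this is
$O(k)\cdot\lp$.
\end{proof}

\subsection{Clusters, separators and centers}\label{sec:clusters}

We turn to Theorem~\ref{thm:any}. Let $x$ be an optimal LP solution. A
\emph{test} is a triple $(s,t,X)$ with $X\subseteq V-\{s,t\}$ and
$|X|<k_{st}$. By Menger's theorem, a subgraph $H$ is feasible if $H-X$ has an
$s,t$-path for every test. We use only the following property of $x$:
\begin{equation}\label{eq:unit}
\mbox{for every test, $G-X$ has an $s,t$-flow of value one under the edge
capacities $x$.}
\end{equation}

Let $N=|V|+|E|$. Replace each $x_e$ by $\min\{1,\lfloor2Nx_e\rfloor/N\}$ and
delete the edges of value zero. This at most doubles the cost. A cut of
capacity at least one keeps capacity at least one, so \eqref{eq:unit} still
holds.

Let $\hG$ be the incidence graph of $G$. Its \emph{nodes} are the vertices and
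the edges of $G$. Each edge $e$ is joined to its two ends by \emph{links} of
capacity $x_e$. Vertices have cost zero. To \emph{buy} a subgraph of $\hG$
means to buy all its nodes. Let $\rho=\lceil c_0k\log^2N\rceil$ for a large
constant $c_0$, and define node weights
\[
u(v)=1\quad(v\in V),\qquad u(e)=\min\{1,\rho x_e\}\quad(e\in E).
\]
A node is \emph{heavy} if its weight is one, and \emph{light} otherwise.

We need the approximate max-flow min-cut theorem for node capacities, in the
case of product demands.

\begin{theorem}[\cite{FHL08}]\label{thm:flowcut}
There is $\beta=O(\log N)$ with the following property. Given a connected node
set $C$ and a nonempty $S\subseteq C$, one can find in polynomial time either
\begin{itemize}
\item[(i)] for all $a,b\in S$, a distribution of an $a,b$-path $Q_{ab}$ in $C$
such that
\[
\sum_{a,b\in S}\frac{u(a)u(b)}{u(S)}\Pr[w\in Q_{ab}]\le\beta u(w)
\qquad\mbox{for all } w\in C,\mbox{ or}
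\]
\item[(ii)] a partition $(A,Y,B)$ of $C$, with no link between $A$ and $B$,
such that $u(Y)<u(S\cap(A\cup Y))$ and $u(Y)<u(S\cap(B\cup Y))$.
\end{itemize}
\end{theorem}

\begin{lemma}[Separator Lemma]\label{lmm:sep}
Let $C$ be a connected node set. In expected polynomial time we can find a set
$S\subseteq C$, a sequence of \emph{centers} $z_1,\dots,z_q\in S$, a path $L_i$
in $C$ from $z_i$ to $z_{i+1}$ for each $i<q$, and a path $P_a$ in $C$ from
each $a\in S$ to a center, with the following properties. Every component of
$C-S$ has at most $|C|/2$ nodes, and the quantities
\[
\load_C(w)=|\{i:w\in L_i\}|+\sum_{a\in S:\,w\in P_a}u(a)
\]
satisfy $\load_C(w)=O(\log N)$ for all $w\in C$ and
$\sum_{w\in C}c_w\load_C(w)=O(\log N)\sum_{w\in C}c_wu(w)$.
The hidden constants do not depend on $c_0$.
\end{lemma}

\begin{proof}
Start with $S=C$ and apply Theorem~\ref{thm:flowcut}. In case (ii), assume by
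symmetry that $|A|\le|C|/2$, and replace $S$ by $(S\cap B)\cup Y$. Each new
component lies in $A$ or in an old component, so it has at most $|C|/2$ nodes.
In particular $S$ stays nonempty. The weight $u(S)$ strictly decreases and is a
multiple of $1/N$. So we reach case (i) within $N^2$ steps.

Let $q=\lceil u(S)\rceil$, and draw the centers independently from the
distribution $u/u(S)$ on $S$. Draw $L_i$ as $Q_{z_iz_{i+1}}$. Split $S$ into
$q$ groups of weight at most two, and for $a$ in group $i$ draw $P_a$ as
$Q_{az_i}$. Then
\[
\mathbb E[\load_C(w)]\le\Bigl(\frac{q-1}{u(S)}+1\Bigr)\beta u(w)\le2\beta u(w).
\]
The load consists of three sums: over the groups, over the $L_i$ with $i$ odd,
and over the $L_i$ with $i$ even. Each sum has independent terms in $[0,2]$. By
the Chernoff bound and Markov's inequality, both claimed bounds hold with
probability at least $1/2$. We repeat the sampling until they do.
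\end{proof}

Apply the lemma to each component of $\hG$, and recursively to the components
of $C-S$. We call the sets $C$ that arise \emph{clusters}, and $S=S_C$ the
\emph{separator} of $C$. Each node lies in at most
$h=\lfloor\log N\rfloor+1$ clusters. It lies in exactly one separator, so $P_a$
is defined for every node $a$. Every neighbor of a cluster lies in the
separator of a proper ancestor of that cluster.

Let $\load(w)=\sum_{C\ni w}\load_C(w)$, which is $O(\log^2N)$. For large $c_0$
we have
\begin{equation}\label{eq:load}
(k+1)h\le\rho/2,\qquad \sum_{w\in X}\load(w)\le\rho/2\quad\mbox{whenever }|X|<k.
\end{equation}
Moreover,
\begin{equation}\label{eq:cost}
\sum_wc_w\load(w)=O(\rho\log^2N)\,c(x).
\end{equation}

\subsection{Sampling paths through a cluster}

For a cluster $C$, let $\partial C$ be the set of links with exactly one end in
$C$. Let $C^+$ be the graph $\hG[C]$ together with the links of $\partial C$,
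each ending in a leaf of its own. A \emph{probe} is a connected, possibly
empty, set of links of $C^+$. We use two standard tools.

\begin{theorem}\label{thm:trees}
\leavevmode
\begin{itemize}
\item[(a)] {\rm\cite{Racke08}} Given a connected graph with at most $N$ nodes
and with link capacities, one can compute in polynomial time a distribution on
polynomially many trees as follows. The nodes of each tree are mapped to nodes
of the graph, bijectively on the leaves. Each tree edge $g$ is mapped to a path
between the images of its ends, and its capacity $y_g$ is that of the cut of
the graph which $g$ induces on the leaves. For each link, the expected total
capacity of the tree edges mapped through it is $O(\log N)$ times its own.
\item[(b)] {\rm\cite{GKR00}} Given a rooted tree of size $N^{O(1)}$ with
capacities $y\le1$, one can sample in polynomial time a subtree containing the
root as follows. Each edge $g$ is chosen with probability at most $y_g$. Any
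set of leaves that can receive a unit flow from the root is reached with
probability $\Omega(1/\log N)$.
\end{itemize}
\end{theorem}

\begin{lemma}[Probe Lemma]\label{lmm:probe}
For each cluster $C$ we can sample in polynomial time a list of independent
random probes with the following properties.
\begin{itemize}
\item[(a)] The expected number of probes containing a given link of capacity
$x_e$ is $O(\log^4N)\,x_e$. It is $O(\log^3N)\,x_e$ if the link is in
$\partial C$.
\item[(b)] Let $A,B\subseteq\partial C$ be disjoint, and suppose that $C^+$ has
a flow of value $\lambda\le1$ from the leaves of $A$ to the leaves of $B$. Then
the expected number of probes meeting both $A$ and $B$ is $\Omega(\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:trees}(a) to $\hG[C]$. Consider a tree $\mathcal T$ of
probability $p$. Take its centroid decomposition, and let $\mathcal T_w$ be the
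part with centroid $w$. Each tree node lies in $O(\log N)$ parts. Attach each
link of $\partial C$, with its own capacity, as a pendant edge at the leaf
representing its end in $C$. Do this in $\mathcal T$ and in all parts
containing that leaf.

We make one probe for each $\mathcal T$, each $w$, and each power of two
$f\in[1/(2N),1]$. With probability $1-pf$ the probe is empty. Otherwise we
apply Theorem~\ref{thm:trees}(b) $\Theta(\log N)$ times to $\mathcal T_w$, with
root $w$ and capacities $\min\{1,y/f\}$. The probe is the image in $C^+$ of the
union of these subtrees. An edge $g$ of $\mathcal T$, pendant or not, is chosen
$O(\log^3N)\,p\,y_g$ times in expectation. This gives (a).

For (b), the flow can be routed in every $\mathcal T$, by the definition of
$y$. All capacities are multiples of $1/N$. Hence $\mathcal T$ has an
$A,B$-flow with value in $[\lambda,1]$ whose path values are multiples of
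$1/N$. Assign each path to the first centroid of the decomposition that lies on
it. The paths assigned to $w$ lie in $\mathcal T_w$. Let $f_w$ be their total
value.

If $f_w>0$, consider the probe with $f\in(f_w/2,f_w]$. Under its capacities,
$w$ can send a unit flow to $A$, and it can send a unit flow to $B$. So this
probe meets both sets with probability $\Omega(pf_w)$. Sum over $w$ and
$\mathcal T$.
\end{proof}

\subsection{An $O(k\log^8n)$-approximation algorithm for any $T$}

The algorithm builds the clusters and then proceeds as follows.
\begin{enumerate}
\item Buy the paths $L_i$ of every cluster, and the path $P_a$ of every heavy
node $a$.
\item Perform $c_1\rho$ independent rounds, for a large constant $c_1$. In each
round:
\begin{enumerate}
\item Sample and buy the probes of every cluster $C$. For each link of
$\partial C$ in such a probe, buy $P_a$, where $a$ is the end of the link
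outside $C$.
\item For each edge $e$, buy $P_e$ with probability $x_e$, independently.
\end{enumerate}
\end{enumerate}

\subsubsection{Analysis}

\begin{lemma}\label{lmm:cost}
The expected cost is $O(k\log^8N)\,c(x)$.
\end{lemma}

\begin{proof}
Step 1 costs at most $\sum_wc_w\load(w)$. A link belongs to $C^+$ for at most
$2h$ clusters, so the probes cost $O(\rho h\log^4N)\,c(x)$. For a light node
$e$, Lemma~\ref{lmm:probe}(a) shows that $P_e$ is bought with probability
$O(\rho h\log^3N)\,x_e=O(\log^4N)\,u(e)$. These paths therefore cost
$O(\log^4N)\sum_wc_w\load(w)$. By \eqref{eq:cost}, the total is
$O(\rho\log^6N)\,c(x)$.
\end{proof}

\begin{lemma}\label{lmm:feasible}
The bought edges form a feasible solution with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $\widehat H$ be the subgraph of $\hG$ induced by the bought nodes, and fix
a test $(s,t,X)$. We reduce the test to at most $2^\rho$ events, each of which
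fails with very small probability.

\emph{Damaged clusters.} Call a cluster \emph{damaged} if it meets
$X\cup\{s,t\}$. There are at most $(k+1)h$ damaged clusters. Let $Z$ be the
union of their separators, so that $X\cup\{s,t\}\subseteq Z$. Every node
outside $Z$ lies in a maximal undamaged cluster. Such a cluster is disjoint
from $Z$ and has all its neighbors in $Z$.

\emph{Anchors.} Call $a\in Z-X$ \emph{cut off} if $P_a$ meets $X$. Let $Z'$ be
obtained from $Z-X$ by removing the light nodes that are cut off. We assign an
\emph{anchor} to each node of $Z'$. A heavy node that is cut off is its own
anchor. In each damaged cluster, split the sequence of centers at every $L_i$
that meets $X$, and let each resulting run be an anchor. A node $a$ that is not
cut off is assigned to the run in which $P_a$ ends.

Each heavy node that is cut off, and each $L_i$ that meets $X$, adds at least
one to the load of $X$. By \eqref{eq:load}, there are at most $\rho$ anchors.
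They do not depend on Step 2.

Call $a\in Z'$ \emph{active} if $P_a$ is bought. All heavy nodes of $Z'$ are
active, including $s$ and $t$. Two active nodes with the same anchor are
connected in $\widehat H-X$.

\emph{Colorings.} Color the anchors red and blue, and give each node of $Z'$
the color of its anchor. We consider only colorings in which $s$ is red and $t$
is blue. Say that a coloring is \emph{crossed} if $\widehat H-X$ connects an
active red node to an active blue node. If all colorings are crossed, then $s$
and $t$ are connected in $\widehat H-X$. Otherwise we could color red exactly
the anchors with an active node in the component of $s$, and this coloring
would not be crossed.

Fix a coloring, and decompose the unit flow of \eqref{eq:unit} into paths of
$\hG-X$. A light node $e$ carries at most $x_e=u(e)/\rho$. By \eqref{eq:load},
the light nodes that are cut off have total weight at most $\rho/2$. So we can
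keep paths of total value $1/2$ that meet $Z$ only in $Z'$.

On each kept path, choose a subpath from a red node to a blue node with no
inner node in $Z$. There are two cases.
\begin{itemize}
\item The subpath is a single link, between a vertex and an edge $e$. The
vertex is active, so the coloring is crossed if Step 2(b) buys $P_e$. This has
probability $x_e$, and the subpaths of this kind at $e$ carry at most $x_e$.
\item The inner nodes lie in one maximal undamaged cluster $C$. Let $A$ and $B$
be the links of $\partial C$ with a red and a blue outer end, respectively.
Since $C$ avoids $X$, the coloring is crossed if a probe of $C$ meets both $A$
and $B$. The subpaths through $C$ form a flow to which
Lemma~\ref{lmm:probe}(b) applies.
\end{itemize}
Thus each round contains independent events, with probabilities summing to
$\Omega(1)$, any one of which crosses the coloring. The coloring is not crossed
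with probability at most $\exp(-\Omega(c_1\rho))$.

There are at most $(N+1)^{k+1}\le2^\rho$ tests, each with at most $2^\rho$
colorings. For large $c_1$, the union bound completes the proof.
\end{proof}

Feasibility can be checked by maximum flow computations, and we repeat the
algorithm until it succeeds. This at most doubles the expected cost. Since
$\log N=O(\log n)$, Theorem~\ref{thm:any} follows.

\section{Integrality gaps of the subset $k$-connectivity problem}
\label{sec:gap}

We first reduce a reachability problem with switches to subset
$k$-connectivity. We then build both families of Theorem~\ref{thm:gap} as
instances of that problem.

\subsection{A reduction from switching networks}

A \emph{network} consists of an undirected graph with edge costs, two vertices
$\sigma$ and $\tau$, two index sets $I$ and $J$, and $m$ \emph{switches}. A
switch is an ordered pair $(P,Q)$ of vertex sets. While it is on, it allows a
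free move from any vertex of $P$ to any vertex of $Q$. Each \emph{scenario}
$(i,j)\in I\times J$ determines which switches are on. We require that each
switch either is always on, or has $|P|=|Q|=1$ and a state that depends on $i$
alone or on $j$ alone.

A \emph{route} uses edges and switches that are on. An edge set $F$ is
\emph{valid} if every scenario has a route from $\sigma$ to $\tau$ whose edges
lie in $F$. A vector $x$ is \emph{fractionally valid} if every scenario has a
random route from $\sigma$ to $\tau$ that uses each edge $e$ with probability
at most $x_e$.

The next reduction adapts the padding technique of~\cite{KKL04,CLNV12} and the
simulation of arcs in~\cite{LN09}.

\begin{lemma}\label{lmm:reduce}
Every network yields an instance of subset $k$-connectivity with
$|T|=|I|+|J|$, $k=|T|+m$ and $O(k)$ additional vertices, in which $\opt$ is the
minimum cost of a valid set and $\lp\le c(x)$ for every fractionally valid $x$.
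\end{lemma}

\begin{proof}
All edges added below are free. Add a clique of terminals $s_i$ ($i\in I$) and
$t_j$ ($j\in J$). Join each $s_i$ to $\sigma$ and each $t_j$ to $\tau$. Add $k$
vertices adjacent to all the $s_i$, and $k$ more adjacent to all the $t_j$. Now
only the pairs $s_i,t_j$ need attention.

For each switch $(P,Q)$ add two adjacent vertices $y$ and $z$. Join $y$ to $P$
and $z$ to $Q$. Join $s_i$ to $y$ if $i$ turns the switch off, and to $z$
otherwise. Join $t_j$ to $z$ if $j$ turns it off, and to $y$ otherwise.

Fix $s=s_i$, $t=t_j$ and an edge set $F$. We claim that $F$ and the free edges
contain $k$ openly disjoint $s,t$-paths if and only if $F$ gives a route from
$\sigma$ to $\tau$ in scenario $(i,j)$.

The clique supplies $|T|-1$ paths. A switch that is off supplies a common
neighbor of $s$ and $t$, and a switch that is on supplies the path $s,z,y,t$.
These are $k-1$ paths. Suppose that a route exists. A shortest one repeats no
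vertex and no switch. Let its switches have the vertices
$y_1,z_1,\dots,y_p,z_p$, in order. We replace their $p$ paths by the $p+1$
paths
\[
(s,\sigma,\dots,y_1,t),\quad(s,z_1,\dots,y_2,t),\quad\dots,\quad
(s,z_p,\dots,\tau,t).
\]

Conversely, suppose that the set $R$ of network vertices reachable from
$\sigma$ misses $\tau$. Delete the edge $st$, the other terminals, and one
vertex of each switch, chosen as follows.
\begin{itemize}
\item If the switch is off, delete the common neighbor of $s$ and $t$. The
other vertex of the switch becomes a leaf.
\item If it is on and $Q\subseteq R$, delete $y$.
\item If it is on and $Q\not\subseteq R$, delete $z$. Here $P\cap R=\emptyset$.
\end{itemize}
No remaining edge or switch vertex connects $R\cup\{s\}$ to $t$ or to a network
vertex outside $R$. So one edge and $k-2$ vertices separate $s$ from $t$, which
proves the claim.

The statement about $\opt$ follows. Averaging the systems of $k$ paths over a
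random route gives the flow required by the LP, with value one on the free
edges.
\end{proof}

\subsection{A nearly linear gap}

A Bene\v s network~\cite{Benes65} is an acyclic digraph with $K$ inputs, $K$
outputs and $O(K\log K)$ arcs, in which any one-to-one assignment of inputs to
outputs can be realized by vertex-disjoint paths. We regard its arcs as
switches and turn on exactly the arcs of the desired paths. We call the result
a \emph{router}.

A \emph{bundle of width $M\ge2$} is defined like a network, with $M$ inputs and
$M$ outputs in place of $\sigma$ and $\tau$. The states of its switches depend
only on $i\in I$. We require that, for every $i$, no route leads from input $a$
to an output other than output $a$. An edge set \emph{serves} $(i,a)$ if, under
$i$, it gives a route from input $a$ to output $a$.

To \emph{chain} a bundle, take $d=2\lceil\log M\rceil$ copies of it. Connect
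the outputs of each copy to the inputs of the next by a router, which realizes
a permutation depending on $j\in J$, where $|J|=2M+1$. Two more switches, always
on, lead from $\sigma$ to the first inputs and from the last outputs to $\tau$.
For each $j$, the permutations divide the $dM$ \emph{positions} (copy, input)
into $M$ \emph{threads}, each with one position in every copy. Every route from
$\sigma$ to $\tau$ follows a thread.

\begin{lemma}\label{lmm:chain}
The permutations can be chosen so that, for every $i\in I$, every valid set
serves more than $dM/2$ positions under $i$.
\end{lemma}

\begin{proof}
Choose all permutations uniformly and independently. Fix a set of at most
$dM/2$ positions, with $n_\ell$ of them in copy $\ell$. For a fixed $j$, the
expected number of threads inside this set is
$M\prod_\ell(n_\ell/M)\le M2^{-d}\le2^{-d/2}$, by the AM--GM inequality. So the
set contains a thread for every $j$ with probability at most
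$2^{-d(2M+1)/2}<2^{-dM}$. There are at most $2^{dM}$ such sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(i)]
Chain the bundle that consists of $M$ disjoint edges of unit cost, with
$|I|=1$, and apply Lemma~\ref{lmm:reduce}. Then $k=\Theta(M\log^2M)$, $n=O(k)$
and $\opt>dM/2$. A uniformly random thread shows that $x_e=1/M$ is fractionally
valid, so $\lp\le d$. The gap is at least $M/2=\Omega(k/\log^2k)$.

Let $s$ be the only terminal indexed by $I$. All other pairs of terminals are
$k$-connected for free, so the same gap holds for the rooted problem with root
$s$. To increase $|T|$, subdivide the edges $st_j$ and add any number of new
terminals with the same neighbors as $s$. They are $k$-connected to $s$ and to
each other for free, and they can use the paths of $s$ to reach each $t_j$. In
the cut of Lemma~\ref{lmm:reduce}, we delete the vertex subdividing $st$, and
the new terminals lie on the side of $s$. So both bounds are unchanged.
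\end{proof}

\subsection{A superlinear gap for $|T|<k$}

We replace the edges of the preceding bundle by a gadget that has a gap of its
own.

\begin{lemma}\label{lmm:gadget}
For every large $M$ there is a graph with unit edge costs, pairs of vertex sets
$(A_i,B_i)$ for $i=1,\dots,M$, and a vector $x$ of cost $O(M)$, such that:
\begin{itemize}
\item[(a)] for each $i$, some random $A_i,B_i$-path uses each edge $e$ with
probability at most $x_e$;
\item[(b)] an edge set that connects $j$ of the pairs has
$\Omega(j\sqrt{M/\log M})$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=4M$ and $\Delta=M^4$. The vertex set is $\mathbb Z_{2L}^M$, with
$A_i=\{v:v_i=0\}$ and $B_i=\{v:v_i=L\}$. Two vertices that differ by $\pm1$ in
every coordinate are joined with probability $\Delta/2^M$, independently. We
measure $\ell_1$-distance using the cyclic distance in each coordinate. With
positive probability both of the following hold.
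\begin{itemize}
\item[(1)] For each vertex and each $i$, the number of its edges that increase
coordinate $i$, and the number that decrease it, are both $(1\pm1/L)\Delta/2$.
\item[(2)] The ends of every path with at most $M$ edges have $\ell_1$-distance
at most $\Lambda=c_2M\sqrt{M\log M}$, where $c_2$ is a large constant.
\end{itemize}
Indeed, (1) consists of $2^{O(M\log M)}$ conditions, and by the Chernoff bound
each fails with probability $2^{-\Omega(M^2)}$. For (2), apply Hoeffding's
inequality to each of the $2^M$ sign patterns. Among the $2^{M\ell}$ sequences
of $\ell\le M$ steps, a fraction of at most $2^Me^{-\Lambda^2/(2M^2)}$ move
farther than $\Lambda$. A path with $\ell$ edges is present with probability
$(\Delta/2^M)^\ell$. So the expected number of paths violating (2) is at most
$M(2L)^M\Delta^M2^Me^{-\Lambda^2/(2M^2)}=o(1)$.

For (a), start at a uniformly random vertex of $A_i$ and take $L$ steps, each
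along a uniformly random edge that increases coordinate $i$. By (1), the
largest probability of a vertex grows by a factor of at most $(L+1)/(L-1)$ per
step. So each edge is used with probability $O(1/(\Delta|A_i|))$. Let $x_e$ be
this bound, which is the same for all $i$. There are at most $2L|A_i|\Delta$
edges, so $x$ costs $O(M)$.

It suffices to prove (b) for a connected set of $S$ edges. Take a closed walk
of length $2S$ through all of them, and mark its start and every $M$-th vertex
after it. By (2), the $\ell_1$-distances between consecutive marks sum to at
most $(2S/M)\Lambda$. If the walk meets $A_i$ and $B_i$, then two marks are at
distance at least $L-2M=2M$ in coordinate $i$. Hence $2Mj\le(2S/M)\Lambda$,
that is, $S\ge jM^2/\Lambda$.
\end{proof}

We want about $M$ copies of this gadget, and each scenario should select one
pair in many of them. Separate switches for each copy would make $k$ about
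$M^2$. We share the switches by means of Behrend's sphere
construction~\cite{Behrend46}, as in constructions of dense graphs made of
large induced matchings (see~\cite{AMS12}).

\begin{proof}[Proof of Theorem~\ref{thm:gap}(ii)]
Let $q$ be large, $b=2^q$, $D=\{0,\dots,b-1\}^q$ and
$M=\lfloor b^{q-2}/q\rfloor$. Inner products of vectors in $D$ take at most
$qb^2$ values. So there is a set $I\subseteq D$ of $M$ vectors of equal
Euclidean norm. Likewise, for each $g\in I$ there are distinct points
$p_{g,1},\dots,p_{g,M}\in D$ that have the same inner product with $g$.

For each $p\in D$ take a copy $G_p$ of the gadget, with its pairs
$(A_{p,g},B_{p,g})$ indexed by $g\in I$. For each vector $v$ of the form $p+g$,
add a vertex $\mathrm{in}(v)$ and a switch from it to
$\bigcup_{p+g=v}A_{p,g}$. For each $v$ of the form $p-g$, add a vertex
$\mathrm{out}(v)$ and a switch from $\bigcup_{p-g=v}B_{p,g}$ to it. These
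switches are always on, and there are at most $2(2b)^q$ of them. Finally add
two routers. Under $g$, the first leads input $a$ to $\mathrm{in}(p_{g,a}+g)$,
and the second leads $\mathrm{out}(p_{g,a}-g)$ to output $a$.

Consider a route under $g$ from input $a$ to output $a'$. It passes through a
single gadget $G_p$, from some $A_{p,g_1}$ to some $B_{p,g_2}$, where
\[
p+g_1=p_{g,a}+g,\qquad p-g_2=p_{g,a'}-g .
\]
Subtracting and taking the inner product with $g$ gives
$\langle g_1+g_2,g\rangle=2\|g\|^2$. The three vectors have equal norms, so
$g_1=g_2=g$. Hence $p=p_{g,a}$ and $a'=a$. We have therefore built a bundle of
width $M$, and an edge set serves $(g,a)$ exactly when it connects pair $g$ in
the gadget $G_{p_{g,a}}$. Chain this bundle and apply Lemma~\ref{lmm:reduce}.

\medskip\noindent{\bf Fractional cost:}
In any scenario, follow a uniformly random thread, using
Lemma~\ref{lmm:gadget}(a) inside the gadgets. Each gadget is entered with
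probability at most $1/M$. So $x/M$ on each of the $db^q$ gadgets is
fractionally valid, and $\lp=O(db^q)$.

\medskip\noindent{\bf Integral cost:}
By Lemma~\ref{lmm:chain}, for each of the $M$ vectors $g$, a valid set connects
pair $g$ in more than $dM/2$ gadgets. Summing Lemma~\ref{lmm:gadget}(b) over
the gadgets gives $\opt=\Omega(dM^2\sqrt{M/\log M})$.

\medskip
Since $b^q=2^{q^2}$ and $M=2^{q^2-O(q)}$, the gap is at least
$2^{3q^2/2-O(q)}$. There are $3M+1$ terminals and $O(d)$ routers, each of width
at most $(2b)^q$. Hence $k=2^{q^2\pm O(q)}$, and $|T|=k-m<k$. The gap is thus
at least $k^{3/2}/2^{O(\sqrt{\log k})}$.
\end{proof}

\section{Conclusions and Discussions}

For the rooted problem, and for subset $k$-connectivity with
$|T|\ge k+\sqrt k\log k$, the integrality gap of the standard LP lies between
$\Omega(k/\log^2k)$ and $O(k)$. For arbitrary $T$, and for VC-SNDP, it is
linear in $k$ up to factors polylogarithmic in $n$. By
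Theorem~\ref{thm:gap}(ii), these cannot be replaced by factors
polylogarithmic in $k$.

One range remains. If $|T|<k+\sqrt k\log k$ and $k=O(\log^8n)$, our algorithms
do not improve the earlier guarantees. As a function of $k$ alone, the gap of
subset $k$-connectivity lies between $k^{3/2-o(1)}$ and $O(k^2)$. Our lower
bounds concern the standard LP only. They leave open whether another method
gives a near-linear guarantee that is independent of $n$.

\end{document}
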